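\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{mem}{Example}[section]
\newtheorem{defin}{Definition}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cS}{{\cal S}}
\newcommand{\vol}{\mathrm{vol}}
\begin{document}
\title{The Symplectic Cones and the Symplectic Packings of Four-Manifolds with Arbitrary $b^+_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this paper is a group of theorems on symplectic four-manifolds which have so far required $b^+_2=1$. Under that hypothesis three basic questions have been answered. T.J. Li and A. Liu [LL] determined the classes which contain symplectic forms. McDuff [Mc3] proved that a deformation between cohomologous symplectic forms can be replaced by an isotopy. The ball packing problem was solved through the work of McDuff--Polterovich [MP], Biran [B1], McDuff [Mc3] and Li--Liu. We extend the three results to closed symplectic four-manifolds with arbitrary $b^+_2$.

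The known proofs inflate along the curves provided by Seiberg--Witten wall crossing, and these curves are missing when $b^+_2>1$. Liu's paper on the family blowup formula [Liu] isolates the difficulty. It produces curves with prescribed multiplicities when $b^+_2=1$ (corollary 2.1) and shows that the corresponding invariants vanish when $b^+_2>1$ (proposition 2.3). It explains that on an algebraic surface such curves are accounted for by a family of real dimension $2p_g=b^+_2-1$, and warns that an actual family of this kind can seldom be expected. We show that, for the three questions above, $b^+_2-1$ parameters are always available and always suffice. They are directions in which the class of the symplectic form is allowed to move. For a large class of non-K\"ahler manifolds we then remove the parameters altogether.

For $b^+_2>1$, packings were known to be unobstructed for sufficiently small balls ([B2], [BHO]), and for K\"ahler tori and $K3$ surfaces ([LMS], [EV1], [EV2]). Symplectic cones were known for special manifolds such as elliptic surfaces [DL], and Li--Usher [LU] showed how to enlarge a K\"ahler cone across a negative curve.

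Our method replaces curves by closed positive currents, through Sullivan's duality [Su], and uses no gauge theory. It owes a substantial debt to the recent proof of Donaldson's tamed-to-compatible conjecture [O]. The angular estimate in lemma \ref{pairing}, and the closedness of the part of a current with positive density, come from that paper, where they are proved for a more general class of currents.

The paper is arranged as follows. In section \ref{currents} we describe the cone of taming forms by means of currents. Main theorem \ref{cone} is proved in section \ref{sec-cone}, with an application to winding families. Section \ref{sec-blow} contains the blowing up construction and the proof of main theorem \ref{pack}. In section \ref{sec-fixed} we treat a fixed symplectic form and prove main theorem \ref{fixed}.

\medskip

We first fix the notation. Let $M$ be a closed connected four-manifold and let $\cS$ be a deformation class, that is, a path component of the space of symplectic forms on $M$. We assume throughout that $(M,\cS)$ is {\em not rational or ruled}, where these terms include blowups. This is automatic when $b^+_2>1$. We use two results of McDuff ([Mc1], [Mc2], see also [W]).

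\noindent (M1). If a closed symplectic four-manifold contains, for some tame $J$, a somewhere injective $J$-holomorphic sphere with $c_1\geq 2$, then it is rational or ruled.

\noindent (M2). If it is not rational or ruled, the classes of its symplectic spheres of square $-1$ are finitely many mutually orthogonal classes $E_1,\dots,E_n$, which depend only on $\cS$.

Choose any maximal negative definite subspace $H^-\subset H^2(M,\R)$ containing the $E_i$, and let $H^+$ be its orthogonal complement. Write $x=x^++x^-$ and $|x^\pm|=|x^\pm\cdot x^\pm|^{1/2}$. Define
$$\Phi:\cS\longrightarrow {\cal C}=\{v\in H^-:\ v\cdot E_i>0 \hbox{ for all } i\}\times(0,\infty),\qquad \Phi(\omega)=([\omega]^-,[\omega]^2).$$
Along a fiber of $\Phi$ the class $[\omega]$ moves in a sphere of dimension $b^+_2-1$.

\begin{main}\label{cone}
(The cone and the deformations) The map $\Phi$ is surjective and its fibers are path connected.
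\end{main}

When $b^+_2=1$ the sphere is zero-dimensional, and the two assertions are the theorems of Li--Liu and of McDuff quoted above.

A {\em concave toric domain} is a set $X_\Omega=\{z\in\C^2:(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}$, where $\Omega$ is the compact region bounded by the two positive axes and the graph of a convex function joining them. Balls and ellipsoids are examples. We write $\vol(X)=\int_X\omega_{std}^2$.

\begin{main}\label{pack}
(Packing after deformation) Let $X$ be a finite disjoint union of concave toric domains, and let $(v,V)\in{\cal C}$ with $V>\vol(X)$. Then $X$ embeds symplectically into $(M,\omega)$ for some $\omega\in\Phi^{-1}(v,V)$.
\end{main}

Thus volume is the only obstruction to packing which survives deformation. In particular, every closed symplectic four-manifold with $b^+_2>1$ can be deformed so that a single ball fills all but an arbitrarily small fraction of it.

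To state the last theorem, recall the symplectic sum ([G], [MW]). Let $(M_0,\omega_0)$ be closed and possibly disconnected. Let $\Sigma_e^+,\Sigma_e^-$ be pairs of connected symplectic surfaces, all disjoint, where the members of each pair have equal genus, equal area and opposite self-intersection. Replace each surface by its normal circle bundle and glue these in pairs. The result $(M,\omega)$ contains circle bundles $Y_e\to\Sigma_e$, and $M-\bigcup Y_e$ is symplectomorphic to $M_0-\bigcup\Sigma_e^\pm$.

\begin{main}\label{fixed}
(Packing a fixed form) Suppose that $(M,\omega)$ is not rational or ruled, and that one of the following holds.

\noindent (a). $M$ contains $b^+_2-1$ disjoint Lagrangian tori which are linearly independent in $H_2(M,\R)$.

\noindent (b). $(M,\omega)$ is a symplectic sum in which each component of $M_0$ either has $b^+_2=1$, or is K\"ahler with the $\Sigma_e^\pm$ in it complex curves.

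Then a finite disjoint union $X$ of concave toric domains embeds symplectically into $(M,\omega)$ if and only if $\vol(X)<[\omega]^2$.
\end{main}

This covers knot surgery manifolds, twisted fiber sums and products of a circle with a fibered three-manifold. We do not prove that the conclusion of main theorem \ref{fixed} holds for every symplectic form. See remark \ref{limit}.

\section{The Closed Positive Currents and the Taming Cone}\label{currents}

In this section $J$ is a smooth almost complex structure tamed by a symplectic form $\omega$ on any closed four-manifold $M$. Give $M$ the metric $\frac12(\omega(u,Ju')+\omega(u',Ju))$, with fundamental form $F$. Let ${\bf P}\to M$ be the bundle of bivectors $\ell=e\wedge Je$ with $|e|=1$, so that $\omega(\ell)=F(\ell)=1$. A {\em positive current} is a functional on two-forms
$$T(\alpha)=\int_{\bf P}\alpha(\ell)\,d\Lambda,$$
where $\Lambda$ is a finite positive measure. Let $\mu$ be the projection of $\Lambda$ to $M$. If $T$ is closed it has a Poincar\'e dual class $[T]$, and $[\omega]\cdot[T]=\mu(M)$.

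A {\em curve} is the image of a somewhere injective $J$-holomorphic map from a closed connected surface. It is {\em negative} if its self-intersection is negative. A class is {\em tame} if it contains a symplectic form taming $J$. The letter $C$, when it is not a curve, denotes a constant independent of the small parameters.

\begin{lemm}\label{sullivan}
{\rm [Su]} A class $c$ is tame if $c\cdot[T]>0$ for every nonzero closed positive current $T$.
\end{lemm}

\noindent Proof: The closed forms in $c$ define an affine subspace of $C^0({\bf P})$. If it misses the open cone of positive functions, the Hahn--Banach theorem gives a nonzero positive measure which vanishes on exact forms and is nonpositive on $c$. $\Box$

\begin{lemm}\label{lelong}
If $T$ is closed and positive, $e^{Cr}r^{-2}\mu(B_r(x))$ is nondecreasing for $r\leq r_0$, uniformly in $x$. Hence $\mu(B_r(x))\leq Cr^2$, and the bounded Borel function $\nu(x)=\lim_{r\to0}\mu(B_r(x))/\pi r^2$ is defined everywhere.
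\end{lemm}

\noindent Proof: In normal coordinates $z$ at $x$, put $\lambda=\frac12\iota_zF_x$. Then $d\lambda(\ell)=1+O(|z|)$ and $(d|z|\wedge\lambda)(\ell)\leq\frac12|z|(1+O(|z|))$. Let $\phi$ be a nonincreasing cutoff on $[0,1]$ and $m(r)=\int\phi(|z|/r)\,d\mu$. The identity $T(d(\phi(|z|/r)\lambda))=0$ gives $rm'(r)\geq(2-Cr)m(r)$. Integrate, and let $\phi$ increase to $1$ on $[0,1)$. $\Box$

\medskip

Write $d=d(x,y)$, and let $P$ be parallel transport from $y$ to $x$. Put
$$G_t(x,y)=(4\pi t)^{-2}e^{-d^2/4t}\chi(d),\qquad \rho_t(x)=4\pi t\int G_t(x,y)\,d\mu(y),$$
where $\chi$ is a cutoff below the injectivity radius. By lemma \ref{lelong}, $\rho_t$ and $\int(d^2+t)G_t\,d\mu(y)$ are uniformly bounded for $t\leq1$. As $t\to0$ they converge pointwise to $\nu$ and to a fixed multiple of $\nu$, respectively.

\begin{lemm}\label{pairing}
Let $T,T'$ be closed positive currents, and mark the data of $T'$ with primes. Then
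\begin{gather}
[T]\cdot[T']\geq-C\int\nu'\,d\mu, \label{inter}\\
\iint G_t\,|\ell-P\ell'|^2\,d\Lambda(x,\ell)\,d\Lambda(y,\ell')\leq C\qquad(0<t\leq1). \label{angle}
\end{gather}
\end{lemm}

\noindent Proof: The heat operator on two-forms preserves cohomology classes. So $[T]\cdot[T']=\iint\langle\ell,k_t(x,y)*\ell'\rangle\,d\Lambda\,d\Lambda'$ for its kernel $k_t$. By the short time expansion ([BGV], theorem 2.30),
$$k_t=G_t\,(P+O(d^2+t))+O(t).$$
The self-dual part of $\ell$ is $F/2$, and both parts of $\ell$ have squared norm $\frac12$. Therefore
$$\langle\ell,*P\ell'\rangle=\tfrac12|\ell-P\ell'|^2-\tfrac14|F_x-PF_y|^2,$$
and the last term is $O(d^2)$. It follows that
$$[T]\cdot[T']\geq\tfrac12\iint G_t|\ell-P\ell'|^2\,d\Lambda\,d\Lambda'-C\iint(d^2+t)G_t\,d\mu\,d\mu'-Ct.$$
Dominated convergence gives (\ref{inter}). Taking $T'=T$ gives (\ref{angle}). $\Box$

\begin{lemm}\label{chain}
For a closed positive $T$ there is a vector field $\xi\in L^2(\mu)$ such that, for all $f\in C^1(\R)$ and all smooth one-forms $\beta$,
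\begin{equation}\label{chainrule}
T(f(\nu)\,d\beta)=-\int f'(\nu)\,\beta(\xi)\,d\mu.
\end{equation}
\end{lemm}

\noindent Proof: Fix $\ell=e\wedge Je$ at $x$ and put $z=\exp_x^{-1}(y)$. Up to an exponentially small error,
$$d\rho_t(e)=2\pi\int G_t\,\langle z,e\rangle\,d\mu(y).$$
Apply $T$ to the differential of the one-form $G_t(x,\cdot)\langle Je,dz\rangle$. This shows that $\int G_t\,(\langle z,dz\rangle\wedge\langle Je,dz\rangle)(\ell')\,d\Lambda$ is exponentially small. On the other hand
$$(\langle z,dz\rangle\wedge\langle Je,dz\rangle)(\ell')=\langle z,e\rangle+O(d\,|\ell-P\ell'|+d^3).$$
Subtracting, and using Cauchy--Schwarz with $\int d^2G_t\,d\mu\leq C$, we get
$$|d\rho_t(e)|^2\leq C\int G_t|\ell-P\ell'|^2\,d\Lambda(y,\ell')+C.$$
The same bound holds for $Je$. Define $\xi_t$ by $T(d\rho_t\wedge\beta)=\int\beta(\xi_t)\,d\mu$. By (\ref{angle}) the $\xi_t$ are bounded in $L^2(\mu)$. Let $\xi$ be a weak limit along a sequence $t\to0$. Since $\rho_t\to\nu$ pointwise and boundedly, the identity $T(d(f(\rho_t)\beta))=0$ converges to (\ref{chainrule}). $\Box$

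\medskip

We need three results from geometric measure theory.

\noindent (G1). If a $2$-current and its boundary have finite mass, and its mass measure has positive upper $2$-density almost everywhere, then it is rectifiable with real multiplicity ([Si], theorem 32.1).

\noindent (G2). If the boundary of an integer rectifiable current has finite mass, it is integer rectifiable ([Si], theorem 30.3).

\noindent (G3). A closed positive integer rectifiable current in a closed almost complex four-manifold is a finite sum of curves. This is the theorem of Rivi\`ere--Tian [RT], whose hypothesis of local compatibility always holds in dimension four [Le].

\medskip

The next statement is Siu's decomposition, in the form in which we need it. Elkhadhra [El] had earlier studied the restriction of a positive current to a given $J$-analytic set.

\begin{theo}\label{siu}
A closed positive current is a countable sum $T=T_0+\sum_is_iC_i$, convergent in mass, where $s_i>0$, the $C_i$ are distinct curves, and $T_0$ is closed and positive. Moreover $[T_0]^2\geq0$, and $[T_0]\cdot C\geq0$ for every curve $C$.
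\end{theo}

\noindent Proof: By (\ref{chainrule}) with $f(s)=s$, the boundary of $\nu T$ has finite mass. By differentiation of measures, $\nu T$ has positive density at almost every point of its mass measure. So (G1) shows that $1_{\{\nu>0\}}T$ is rectifiable. A decomposable average of elements of ${\bf P}_x$ lies in ${\bf P}_x$, so its tangent planes are complex lines. Its multiplicity equals the density $\nu$ almost everywhere. Hence, for $c>0$,
$$R_c=\nu^{-1}1_{\{\nu>c\}}T$$
is a positive rectifiable current of multiplicity one.

We claim that $\xi=0$ almost everywhere on $\{\nu>0\}$. Let $m=\nu_*\mu$, and disintegrate $\mu=\int\mu_c\,dm(c)$ with $\mu_c$ carried by $\{\nu=c\}$. Take $f(s)=h(s)/s$ in (\ref{chainrule}), where $h$ is smooth and vanishes near $(-\infty,0]$. This gives
$$\int h'(c)R_c(d\beta)\,dc=\int h'(c)\Big(\int_{\nu>c}\frac{\beta(\xi)}{\nu^2}\,d\mu\Big)dc-\int\frac{h'(c)}{c}\Big(\int\beta(\xi)\,d\mu_c\Big)dm(c).$$
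Here $h'$ is an arbitrary test function on $(0,\infty)$. Compare the absolutely continuous parts, using a countable $C^1$-dense set of forms $\beta$. If $m'$ is the density of the absolutely continuous part of $m$, then for Lebesgue almost every $c$,
$$\partial R_c=1_{\{\nu>c\}}\,\nu^{-2}\xi\,\mu-\frac{m'(c)}{c}\,\xi\,\mu_c ,$$
and both terms have finite mass. By (G2), $\partial R_c$ is carried by a set of finite length. Such a set is $\mu$-null by lemma \ref{lelong}. The two terms live on the disjoint sets $\{\nu>c\}$ and $\{\nu=c\}$, so the first one vanishes. This proves the claim.

Now (\ref{chainrule}) says that $f(\nu)T$ is closed whenever $f$ vanishes near $0$. By approximation every $R_c$ is closed. By (G3) it is a sum of finitely many distinct curves, and this finite set decreases as $c$ increases. Hence $1_{\{\nu>0\}}T=\int_0^\infty R_c\,dc$ has the form $\sum s_iC_i$, and $T_0=1_{\{\nu=0\}}T$ is closed.

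The measure $\mu_0$ of $T_0$ has density zero $\mu_0$-almost everywhere. So (\ref{inter}) gives $[T_0]^2\geq0$. For the same reason $\mu_0$ does not charge a set of finite area, such as a curve $C$. Then (\ref{inter}) with $T'=C$ gives $[T_0]\cdot C\geq0$. $\Box$

\begin{prop}\label{criterion}
Let $N_J$ be the set of classes of closed positive currents which pair nonnegatively with every negative curve. It is a closed convex cone, and $y^2\geq0$ for all $y\in N_J$. A class is tame if and only if it is positive on every negative curve and on $N_J-\{0\}$.
\end{prop}

\noindent Proof: Convexity is clear, and closedness follows from the weak compactness of measures of bounded mass. By theorem \ref{siu}, the class of a closed positive current is $y=y'+\sum s_iC_i$, where the $C_i$ are negative and $y'$ collects $T_0$ and the other curves. Distinct curves intersect nonnegatively. Hence $y'^2\geq0$ and $y'\in N_J$. The criterion now follows from lemma \ref{sullivan}. If $y\in N_J$, then $y^2\geq y\cdot y'\geq y'^2\geq0$. $\Box$

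\section{The Proof of the Cone Theorem}\label{sec-cone}

Recall the transversality theorem for somewhere injective curves ([MS], [W]). If $J$ is perturbed generically on an open set, every curve $C$ of genus $g$ which meets this set has index $2(c_1(C)+g-1)\geq0$. Along a generic path or loop the index is at least $-1$, and therefore again nonnegative, since it is even. The adjunction formula $C^2=c_1(C)+2g-2+2\delta$ then gives $C^2\geq g-1+2\delta$. So we have:

\begin{lemm}\label{generic}
For a generic $J$, and for every member of a generic path or loop, a negative curve meeting the region of perturbation is an embedded sphere of square $-1$.
\end{lemm}

The following proposition is where the $b^+_2-1$ parameters appear. Its proof is the minimax argument familiar from the extension theory of monotone operators.

\begin{prop}\label{minimax}
Let $J$ be tamed by a symplectic form on a closed four-manifold. Let $H^-$ be a maximal negative definite subspace containing the classes of all negative curves, with orthogonal complement $H^+$. Let $v\in H^-$ be positive on all negative curves, and put
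$$K=\{w\in H^+:\ w+v\hbox{ is tame}\}.$$

\noindent (i). For all $w\in K$ and $R>0$ there is $w'\in K$ with $w\cdot w'>R$.

\noindent (ii). For every $V>0$ there is $w\in K$ with $(w+v)^2=V$.
\end{prop}

\noindent Proof: The negative curves are orthogonal to $H^+$. By proposition \ref{criterion}, $w\in K$ exactly when $w+v$ is positive on $N_J-\{0\}$. Moreover $|y^+|\geq|y^-|$ for $y\in N_J$.

(i). The last inequality shows that the projection $N^+$ of $N_J$ to $H^+$ is a closed convex cone. A tame class has positive square, so $|w|>|v|$. If $y\in N_J$ had $y^+=-w$, we would get $(w+v)\cdot y\leq-|w|^2+|v||w|<0$. Thus $-w\notin N^+$. By separation there is $w_0\in H^+$ which is nonnegative on $N_J$ and has $w_0\cdot w>0$. Take $w'=w+tw_0$ with $t$ large.

(ii). Let $a$ be a tame class and $B=\{y\in N_J:a\cdot y=1\}$, a compact convex set. Put $v_1=v-\epsilon a^-$. If $B$ is not empty, the minimax theorem gives
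$$\max_{w_1\in H^+,\ |w_1|\leq|v_1|}\ \min_{y\in B}\ (w_1+v_1)\cdot y=\min_{y\in B}\big(|v_1||y^+|+v_1\cdot y^-\big)\geq0.$$
So in all cases there is $w_1$ with $|w_1|\leq|v_1|$ such that $w_1+v_1$ is nonnegative on $N_J$. Adding $\epsilon a$, we find that $w=w_1+\epsilon a^+$ lies in $K$, and
$$|w|\leq|v|+\epsilon(|a^+|+|a^-|).$$
Thus $(w+v)^2$ takes arbitrarily small positive values on $K$. By (i) it takes arbitrarily large values. Since $K$ is convex, it takes all positive values. $\Box$

\medskip

\noindent Proof of main theorem \ref{cone}: Let $(v,V)\in{\cal C}$. Take $\omega\in\cS$ and a generic $J$ tamed by $\omega$. By lemma \ref{generic} and (M2), every negative curve lies in one of the classes $E_i$. Proposition \ref{minimax} gives a $J$-taming symplectic form with invariants $(v,V)$. The segment joining it to $\omega$ consists of taming forms, so it lies in $\cS$. This proves surjectivity.

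Let $\omega_0,\omega_1\in\Phi^{-1}(v,V)$ and put $\rho^2=V+|v|^2$. Join them by a path $\omega_t$ in $\cS$, and choose a generic path $J_t$, with generic ends, such that $\omega_t$ tames $J_t$. Proposition \ref{minimax} applies to each $J_t$. Let ${\cal A}_t$ be the convex set of $J_t$-taming symplectic forms $\theta$ with $[\theta]^-=v$. A member of ${\cal A}_t$ belongs to ${\cal A}_{t'}$ for all $t'$ near $t$.

By (ii) and a partition of unity, there is a smooth path $\theta_t\in{\cal A}_t$ from $\omega_0$ to $\omega_1$ such that $w_t=[\theta_t]^+$ satisfies $|w_t|\leq\rho$. By (i) and a second partition of unity, there is a smooth path $\theta'_t\in{\cal A}_t$ such that $w'_t=[\theta'_t]^+$ satisfies $w_t\cdot w'_t>\rho^2$. Then $|w'_t|>\rho$ and $w_t\cdot(w'_t-w_t)>0$. So $|(1-s)w_t+sw'_t|^2$ has positive derivative for $0\leq s\leq1$. It equals $\rho^2$ at a unique $s(t)$, which is smooth in $t$ and vanishes at $t=0,1$. The forms $(1-s(t))\theta_t+s(t)\theta'_t$ join $\omega_0$ to $\omega_1$ inside $\Phi^{-1}(v,V)$. $\Box$

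\subsection{Application to Winding Families}

Liu [Liu] emphasizes the families of symplectic forms whose classes wind around the origin of $H^+$. For $b^+_2=2$, one such family determines the whole cone.

\begin{cor}
Suppose that $b^+_2=2$ and that $\cS$ contains a loop $\omega_t$ for which $[\omega_t]^+$ has nonzero winding number. Then a class $c$ is represented by a form in $\cS$ if and only if $c^2>0$ and $c\cdot E_i>0$ for all $i$.
\end{cor}

\noindent Proof: Necessity is clear. Repeat the last proof with a generic loop $J_t$ and $(v,V)=(c^-,c^2)$. We obtain a loop in $\Phi^{-1}(v,V)$ which tames $J_t$. It is linearly homotopic to $\omega_t$ through symplectic forms, so it has the same winding number. Hence its classes cover the circle of radius $|c^+|$ in $H^+$. $\Box$

\section{The Blowing Up Construction and the Proof of the Packing Theorem}\label{sec-blow}

\subsection{The Construction}

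We describe the construction for one domain $X_\Omega$. For a disjoint union it is carried out in disjoint balls, and the forms $\gamma$ below are added. We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

The complement of $\Omega$ in the quadrant $Q$ is convex. So we can choose a Delzant polygon $\Delta\subset Q$ with rational vertices, obtained from $Q$ by finitely many corner cuts, such that $\Delta\cap\Omega=\emptyset$ and the area of $Q-\Delta$ is as close to that of $\Omega$ as we wish. The toric surface of $\Delta$ is an iterated blowup of $\C^2$ at the origin. Let $Z$ be its exceptional locus. Choose $k$ so that $k\Delta$ has integral vertices, and put
$$\varphi=|z|^2+\frac1k\log\sum|z_1^{m_1}z_2^{m_2}|^2,$$
summing over the lattice points on the bounded edges of $k\Delta$. Then $\varphi\to-\infty$ at the origin, and $dd^c\varphi$ extends over $Z$ to a toric K\"ahler form $\omega_\Delta$. Its moment map $(|z_j|^2\,\partial\varphi/\partial|z_j|^2)_{j=1,2}$ has image $\Delta$.

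Let $J$ be tamed by $\omega$ and standard on a neighborhood of the closure of a coordinate ball $U=\{|z|<1\}$ in $M$. Perform the same blowups at the center of $U$, obtaining $\pi:(\tilde M,\tilde J)\to(M,J)$. Let $\zeta$ be a cutoff with compact support in $U$, equal to $1$ for $|z|\leq\frac12$. The form $\gamma=dd^c(\zeta\varphi)$ extends smoothly to $\tilde M$, and $\pi^*\omega+\epsilon\gamma$ tames $\tilde J$ for small $\epsilon>0$.

The components of $Z$ span a negative definite subspace, which is the orthogonal complement of $\pi^*H^2(M,\R)$. The class $[\gamma]$ lies in it and is positive on each component. It is minus the sum of the total transforms of the successive exceptional curves, weighted by the sizes of the corner cuts. Hence
$$|\gamma|^2:=-[\gamma]^2=2\,{\rm area}(Q-\Delta),$$
which is as close to $\vol(X_\Omega)$ as we wish.

Call $J$ {\em adapted} if, in addition, $\tilde J$ is generic outside a small closed ball containing $\bar U$ on which $J$ is standard. Every tame structure is a $C^0$-limit of adapted ones: make it constant on a very small ball, and then perturb it elsewhere.

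\begin{lemm}\label{negative}
If $J$ is adapted, a negative curve of $\tilde J$ is either a component of $Z$ or lies in one of the classes $\pi^*E_i$.
\end{lemm}

\noindent Proof: By the maximum principle, a curve $C$ not contained in $Z$ meets the region of perturbation. If it is negative, it is an embedded sphere with $c_1(C)=1$, by lemma \ref{generic}. The class $\pi^*c_1(M)-c_1(\tilde M)$ is a combination of all the components of $Z$ with positive integer coefficients. If $C$ met $Z$, the sphere $\pi(C)$ would therefore have $c_1\geq2$, contrary to (M1). So $C$ misses $Z$, and (M2) applies to $\pi(C)$. $\Box$

\medskip

For balls, the next lemma is the blowing down argument of [MP]. The use of a regularized maximum of toric potentials follows Witt Nystr\"om [WN].

\begin{lemm}\label{down}
Let $b\in H^2(M,\R)$, and suppose that $\pi^*b+[\gamma]$ is tame for $\tilde J$. Then $b$ contains a $J$-taming symplectic form $\omega'$ such that $X_\Omega$ embeds symplectically into $(M,\omega')$.
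\end{lemm}

\noindent Proof: Let $\tilde\omega$ be a taming form in the given class.

\noindent Step One: We make $\tilde\omega$ equal to $\omega_\Delta$ near $Z$. The two forms have the same periods on $Z$, so $\tilde\omega=\omega_\Delta+d\beta$ on $\pi^{-1}(U)$. Let $u=\log|z|^2$. Let $\chi:\R\to[0,1]$ be $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. Let $\psi$ vanish on $(-\infty,-2]$ and satisfy $\psi''=(\chi')^2$, so that $\psi(t)=Bt+B'$ for $t\geq-1$. Put
$$\tilde\omega_\epsilon=\tilde\omega-d(\chi(\epsilon u)\beta)+A\,dd^c\big(\zeta\cdot(\psi(\epsilon u)-B')\big).$$
This form is cohomologous to $\tilde\omega$ and equals $\omega_\Delta$ near $Z$. On $0<|z|\leq\frac12$ it is
$$(1-\chi)\tilde\omega+\chi\omega_\Delta-\epsilon\chi'\,du\wedge\beta+A\epsilon^2\chi'^2\,du\wedge d^cu+A\epsilon\psi'\,dd^cu.$$
The last term is nonnegative. Fix a Hermitian metric on $\tilde M$ and evaluate on a unit complex line $\ell$. Let $s$ be $\epsilon|\chi'|$ times the norm of $du$ on $\ell$. The value is at least $c_0-C_0s+As^2/4\pi$, where $c_0>0$ and $C_0$ do not depend on $\epsilon$ or $A$. Fix $A$ so that this is positive for all $s$. On $|z|\geq\frac12$ we have $\tilde\omega_\epsilon=\tilde\omega+O(A\epsilon)$. So $\tilde\omega_\epsilon$ tames $\tilde J$ for small $\epsilon$.

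\noindent Step Two: Choose $r$ so that $\tilde\omega_\epsilon=dd^c\varphi$ on $0<|z|<2r$. On this ball let $\varphi_1$ be a regularized maximum of $\varphi$ and $|z|^2-L$, with $L$ large. It is smooth, torus invariant and strictly plurisubharmonic, and it equals $\varphi$ for $|z|\geq r/2$. Replacing $dd^c\varphi$ by $dd^c\varphi_1$ gives a $J$-taming symplectic form $\omega'$ on $M$. Its class is $b$, because restriction to $M-U$ is injective on $H^2$.

\noindent Step Three: The map
$$\Psi(z)=\Big(z_j\sqrt{\pi^{-1}\,\partial\varphi_1/\partial|z_j|^2}\Big)_{j=1,2}$$
satisfies $\Psi^*\omega_{std}=dd^c\varphi_1$, so it is a local diffeomorphism. It is injective where $z_1z_2\neq0$, since $\varphi_1$ is strictly convex in the variables $\log|z_j|^2$ on a convex domain. A local diffeomorphism which is injective off a null set is injective. The sphere $|z|=r$ is sent to points lying over $\Delta$, so its image misses $X_\Omega$. Since $X_\Omega$ is connected and contains $\Psi(0)$, it lies in $\Psi(\{|z|<r\})$. The required embedding is $\Psi^{-1}$. $\Box$

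\medskip

\noindent Proof of main theorem \ref{pack}: Choose the polygons so that $|\gamma|^2<V$. Choose $\omega\in\cS$ and an adapted $J$. The sum of $\pi^*H^-$ and the span of the components of $Z$ is a maximal negative definite subspace of $H^2(\tilde M,\R)$. By lemma \ref{negative} it contains all negative curves, and $\pi^*v+[\gamma]$ is positive on them. Proposition \ref{minimax} gives $w\in H^+$ such that $\pi^*(w+v)+[\gamma]$ is tame and has square $V-|\gamma|^2$. Lemma \ref{down} gives a $J$-taming form $\omega'$ in the class $w+v$, into which $X$ embeds. It lies in $\cS$, and $\Phi(\omega')=(v,V)$. $\Box$

\subsection{Surfaces with Prescribed Multiplicities}

We record an asymptotic counterpart, valid for all $b^+_2$, of corollary 2.1 of [Liu]. Let $\tilde M$ be the blowup of $M$ at $k$ distinct points, with exceptional classes $Z_1,\dots,Z_k$.

\begin{cor}
Let $m_1,\dots,m_k$ be positive integers and let $\epsilon>0$. There are an integer $q>0$ and an integral class $C$ on $M$, with $C^2<(1+\epsilon)q^2\sum m_i^2$, such that $\pi^*C-q\sum m_iZ_i$ is represented by a symplectic surface for some deformation of the blown up form on $\tilde M$.
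\end{cor}

\noindent Proof: Use a single corner cut of size $m_i$ at the $i$-th point. The last proof gives a tame class $\pi^*b-\sum m_iZ_i$ with $b^2<(1+\epsilon)\sum m_i^2$. Tameness is an open condition, so we may take $b$ rational. By Donaldson's theorem [D], a large multiple of a rational symplectic class is represented by a symplectic surface. $\Box$

\section{The Packings of a Fixed Symplectic Form}\label{sec-fixed}

To keep the class of $\omega$ fixed, we need the currents to satisfy the Hodge index inequality approximately. The following property takes the place of holomorphic two-forms. Put $a=[\omega]$.

\begin{defin}
The form $\omega$ is {\em almost Hodge} if for every $\epsilon>0$ there are an $\omega$-tame $J$ and closed two-forms $\eta_j$, $1\leq j\leq b^+_2-1$, such that

\noindent (i). $|\eta_j(u,Ju)|<\epsilon\,\omega(u,Ju)$ for all $u\neq0$;

\noindent (ii). the intersection matrix of the classes $a/\sqrt{a^2}$, $[\eta_j]$ is within $\epsilon$ of the identity.
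\end{defin}

\begin{prop}\label{hodge}
If $\omega$ is almost Hodge, every finite disjoint union $X$ of concave toric domains with $\vol(X)<a^2$ embeds symplectically into $(M,\omega)$.
\end{prop}

\noindent Proof: Choose the polygons so that $|\gamma|^2<a^2$, and take $\epsilon$ small. Condition (i) is $C^0$-open in $J$, so we may assume $J$ adapted. By lemma \ref{negative}, $\pi^*a+[\gamma]$ is positive on the negative curves.

Let $\pi^*y+y'$ be a nonzero element of $N_{\tilde J}$, with $y'$ in the span of the components of $Z$. Pulling (i) back to $\tilde M$ gives $a\cdot y\geq0$ and $|[\eta_j]\cdot y|\leq\epsilon\,a\cdot y$. By (ii), the classes $a$, $[\eta_j]$ span a maximal positive definite subspace. If $a\cdot y$ were zero, $\pi^*y+y'$ would lie in a negative definite subspace, contrary to proposition \ref{criterion}. So $a\cdot y>0$. Projecting $y$ to the positive subspace, and using proposition \ref{criterion} again, we get
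$$-y'^2\leq y^2\leq(1+C\epsilon)\,\frac{(a\cdot y)^2}{a^2},$$
where $C$ depends only on $b^+_2$ and $a^2$. By Cauchy--Schwarz,
$$(\pi^*a+[\gamma])\cdot(\pi^*y+y')\geq(a\cdot y)\Big(1-\sqrt{(1+C\epsilon)|\gamma|^2/a^2}\Big)>0.$$
Thus $\pi^*a+[\gamma]$ is tame. Lemma \ref{down} gives a form $\omega'$ in the class $a$ into which $X$ embeds. Both $\omega$ and $\omega'$ tame $J$, so Moser's theorem applies to the segment between them. $\Box$

\subsection{The Lagrangian Tori}

Each homologically independent Lagrangian torus supplies one of the forms $\eta_j$. The almost complex structure is obtained by collapsing the nearby parallel tori.

\begin{lemm}\label{tori}
Let $L_1,\dots,L_k$ be disjoint Lagrangian tori, linearly independent in $H_2(M,\R)$, and let $W$ be a neighborhood of their union. Let $J$ be $\omega$-tame. Then for small $s>0$ there are $\omega$-tame structures $J_s$, equal to $J$ outside $W$, and closed forms $\eta_1^s,\dots,\eta_k^s$, such that

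\noindent (i). $|\eta_j^s(u,J_su)|\leq Cs\,\omega(u,J_su)$;

\noindent (ii). $[\eta_i^s]\cdot[\eta_j^s]=\delta_{ij}+O(s)$ and $[\eta_j^s]\cdot a=O(s)$;

\noindent (iii). $[\eta_j^s]\cdot[\alpha]=O(s)$ for every fixed closed form $\alpha$ vanishing on $W$.
\end{lemm}

\noindent Proof: Take disjoint Weinstein neighborhoods $W_j=D\times\R^2/{\bf Z}^2$ with closures in $W$, on which $\omega=dx_1\wedge d\theta_1+dx_2\wedge d\theta_2$. Modify $J$ inside $W$, once and for all, so that $J\partial_{x_i}=\partial_{\theta_i}$ on each $W_j$. By linear independence there are closed forms $\sigma_j$ on $M$ which equal $d\theta_1\wedge d\theta_2$ on $W_j$ and vanish on the other $W_i$. Choose $f_j(x)\geq0$ with compact support in $D$ and $\int_{W_j}f_j\,\omega^2=1$. Put
$$\eta_j^s=s^{-1}f_j\,dx_1\wedge dx_2-s\sigma_j,$$
where the first term is extended by zero outside $W_j$. On $W_j$ define $J_s$ by
$$J_s\partial_{x_i}=r\,\partial_{\theta_i},\qquad r=\sqrt{1+f_j/s^2},$$
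and let $J_s=J$ elsewhere. On $W_j$ this is compatible with $\omega$, with metric $r\,dx^2+r^{-1}d\theta^2$, and
$$\eta_j^s=s\,(r^2\,dx_1\wedge dx_2-d\theta_1\wedge d\theta_2)-s\,dx_1\wedge dx_2 .$$
The first term is $J_s$-anti-invariant, so it vanishes on complex lines. The second has norm $s/r\leq s$. On the other $W_i$ the form $\eta_j^s$ vanishes. Outside these neighborhoods it is $-s\sigma_j$, and $J_s$ does not depend on $s$. This proves (i).

On $W_j$ we have $\eta_j^s\wedge\eta_j^s=f_j\,\omega^2$ and $dx_1\wedge dx_2\wedge\omega=0$. All the remaining contributions in (ii) and (iii) carry a factor $s$. $\Box$

\subsection{The Symplectic Sums}

\begin{prop}\label{sums}
A symplectic sum as in main theorem \ref{fixed}(b) is almost Hodge.
\end{prop}

\noindent Proof: Let $M_0$ have $p$ components, and let $\Sigma$ be the union of the $\Sigma_e^\pm$. Use the given complex structure on the K\"ahler components, and any tame structure on the others.

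\noindent Step One: On the K\"ahler components take real parts of holomorphic two-forms, and extend them by zero. This gives anti-invariant closed forms $\eta_1,\dots,\eta_m$ on $M_0$, with $m=b^+_2(M_0)-p$, whose classes are orthonormal and orthogonal to $[\omega_0]$.

These forms pull back to zero on $\Sigma$. By the relative Poincar\'e lemma, $\eta_j=d\beta_j$ near $\Sigma$ with $|\beta_j|\leq Cr$, where $r$ is the distance to $\Sigma$. Given $\epsilon'>0$, choose a logarithmic cutoff $\chi$ supported in this neighborhood, equal to $1$ near $\Sigma$, with $|d\chi|\leq\epsilon'/r$. Replace $\eta_j$ by
$$\eta_j-d(\chi\beta_j)=(1-\chi)\eta_j-d\chi\wedge\beta_j .$$
The new forms vanish near $\Sigma$ and are $O(\epsilon')$ on unit complex lines.

They extend by zero to $M$, with the same intersection numbers, and vanish on a collar $W$ of $\bigcup Y_e$. Keep the almost complex structure outside $W$, and extend it over $W$ as an $\omega$-tame structure.

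\noindent Step Two: The collar is a union of levels $Y_e\times\{t\}$, on each of which $\omega$ is pulled back from $\Sigma_e$. The part of a level lying over a simple closed curve in $\Sigma_e$ is therefore a Lagrangian torus, called a rim torus. Let $R\subset H^2(M,\R)$ be the span of the dual classes of these tori, and let $k=\dim R$. Using distinct levels, we can represent a basis of $R$ by disjoint rim tori in $W$. Lemma \ref{tori} then gives $k$ further forms, without disturbing the first $m$. It remains to prove that $m+k=b^+_2(M)-1$.

\noindent Step Three: The subspace $R$ is isotropic and orthogonal to the $[\eta_j]$, $j\leq m$. So the orthogonal complement $O$ of $R$ and these classes has positive index $b^+_2(M)-m-k$. It contains $a$, so it suffices to show that a positive definite subspace $O'\subset O$ has dimension at most one.

A class in $O'$ vanishes on all rim tori. By the Gysin sequence, its restriction to $Y_e$ is pulled back from $\Sigma_e$. We can therefore represent it by a closed form which near each $Y_e$ is pulled back from $\Sigma_e$. Such a form descends to $M_0$, and has equal integrals over $\Sigma_e^+$ and $\Sigma_e^-$. Doing this for a basis gives an isometric embedding $O'\to H^2(M_0,\R)$. Its image is orthogonal to the $[\eta_j]$ and to the span $I$ of the classes $[\Sigma_e^+]-[\Sigma_e^-]$.

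The subspace $I$ is isotropic and orthogonal to the $[\eta_j]$. We claim that $\dim I\geq p-1$. Since $M$ is connected, the graph formed by the components and the pairs $e$ has a spanning tree. Suppose there were a relation among the classes of the edges of this tree. Some component would contain exactly one of the surfaces occurring in it. Pairing with $\omega_0$ on that component gives a contradiction, and the claim follows.

The form on $O'\oplus I$ is nonnegative. The orthogonal complement of the $[\eta_j]$ in $H^2(M_0,\R)$ has positive index $p$. Hence $\dim O'+\dim I\leq p$, and $\dim O'\leq1$. $\Box$

\medskip

\noindent Proof of main theorem \ref{fixed}: The volume condition is necessary, since $X$ is compact and cannot cover the closed manifold $M$. The form $\omega$ is almost Hodge by lemma \ref{tori} in case (a), and by proposition \ref{sums} in case (b). Proposition \ref{hodge} gives the embedding. $\Box$

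\begin{mem}
Let $N$ be a closed oriented three-manifold fibered over the circle, with connected fibers of positive genus. Give $S^1\times N$ a form $dt\wedge\phi+\sigma$, where $\phi$ is pulled back from the base and $\sigma$ is a closed two-form on $N$, positive on the fibers. Then $b^+_2=b_1(N)$. There are $b_1(N)-1$ simple closed curves in distinct fibers which are independent in $H_1(N,\R)$. Their products with $S^1$ satisfy (a). The Kodaira--Thurston manifold is the simplest non-K\"ahler case.
\end{mem}

\begin{mem}
If $N$ is the zero surgery on a fibered knot, then $b^+_2(S^1\times N)=1$. So the Fintushel--Stern manifolds [FS], obtained by summing $S^1\times N$ with a K\"ahler elliptic surface along a fiber, satisfy (b). This includes infinitely many exotic $K3$ surfaces. Fiber sums of holomorphic Lefschetz fibrations, glued by an arbitrary symplectomorphism of the fiber, also satisfy (b).
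\end{mem}

\begin{rem}\label{limit}
Not every symplectic form is almost Hodge. If $b^+_2>1$, Taubes [T] shows that the canonical class $K$ pairs nonnegatively with every form in $\cS$. Applying this to $\omega\pm\eta_j/\epsilon$ shows that an almost Hodge form satisfies $K^2a^2\leq(K\cdot a)^2$. This fails on a minimal surface of general type with $p_g>0$, for the sum of a K\"ahler form and a large multiple of the real part of a nonzero holomorphic two-form. Main theorems \ref{cone} and \ref{pack} still apply to its deformation class. Whether the embedding in main theorem \ref{pack} exists for {\em every} form in the connected fiber $\Phi^{-1}(v,V)$ remains open.
\end{rem}

\end{document}
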